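# The secondary term in the shape of quartic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-term asymptotic formula is proved for the smoothed count of $S_4$ quartic fields weighted by a smooth, compactly supported function of the lattice shape. The secondary term has order $X^{5/6}$ and the error term saves a further power. For totally real fields the secondary term is shown to charge arithmetic hypersurfaces in the space of shapes. Thus the exact rate of equidistribution of their shapes is $X^{-1/6}$.

## 1. Introduction

Bhargava and Harron [BH] proved that the shapes of $S_4$ quartic fields, ordered by discriminant, equidistribute in the space $\mathscr S$ of rank three lattices up to similarity. For cubic fields the rate of convergence is studied by Hough [H1] and Hough and Lee [HL]. For quartic fields Hough [H2] treats test functions which are cuspidal in both the shape of the field and the shape of its cubic resolvent. In [H3] he calculates the Fourier transform of the condition of maximality in order to refine those estimates. A function of the quartic shape alone is constant in the resolvent, and so lies outside this theory.

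For the unweighted count, Shankar and Tsimerman [ST1], [ST2] obtained a smoothed asymptotic with secondary term $X^{5/6}$ and error $O(X^{13/16+\varepsilon})$. This article obtains the secondary term with the shape included, and shows that it is not uniformly distributed.

### 1.1. Statement of results

Let $\mathscr F_i$ be the set of $S_4$ quartic fields with $i$ complex places. By [B2] it has $\sim c_iX$ members with $|D_K|\le X$. Give $\mathscr S$ its invariant probability measure, and write $\tilde\omega$ for the Mellin transform of $\omega$.

**Theorem 1.** *There are $\delta>0$ and distributions $\nu_0,\nu_1,\nu_2$ on $\mathscr S$ such that, for $\Phi\in C_c^\infty(\mathscr S)$ and $\omega\in C_c^\infty(0,\infty)$,*
$$\sum_{K\in\mathscr F_i}\Phi(\operatorname{sh}K)\,\omega\Big(\frac{|D_K|}X\Big)=c_i\tilde\omega(1)X\int_{\mathscr S}\Phi+\tilde\omega(5/6)\,\nu_i(\Phi)X^{5/6}+O(X^{5/6-\delta}).$$

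For an indefinite integral ternary form $A$, let $\mathscr H(A)\subset\mathscr S$ be the hypersurface of shapes having a Gram matrix $Q$ with $\operatorname{tr}(AQ^{-1})=0$.

**Theorem 2.** *Let $A_0$ be one of a pair of ternary forms which parametrizes the ring of integers of a field in $\mathscr F_0$. There are uniformly bounded $\Phi_\epsilon\in C_c^\infty(\mathscr S)$, supported in a common compact set, such that as $\epsilon\to0$ one has $\Phi_\epsilon\to0$ pointwise off $\mathscr H(A_0)$ while $\nu_0(\Phi_\epsilon)$ tends to a positive limit. In particular, $\nu_0$ is not given by a locally integrable function.*

Since $\nu_0$ is then not a multiple of the invariant measure, the rate in [BH] is determined.

**Corollary.** *The smoothed average of $\Phi(\operatorname{sh}K)$ over $\mathscr F_i$ is $\int\Phi+O(X^{-1/6})$. For $i=0$ there is $\Phi\in C_c^\infty(\mathscr S)$ of mean zero whose average is asymptotic to a non-zero multiple of $X^{-1/6}$.*

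The exponent $\delta$ is not optimized, and non-uniformity is proved only in the totally real case.

The proof fixes the first form of a pair $(A,B)$ and applies Poisson summation in the second, in the spirit of the slicing method of [BST]. The sieve for maximality must be carried beyond moduli of size $X^{1/6}$, although the coefficients typically have size $X^{1/12}$. Two observations make this possible.

- An exact partition of unity forces the frequency to be orthogonal to $A$.
- When $A$ and the frequency are written in a basis of a suitable sublattice, the modulus divides $\det A$. The sum over moduli then costs only a divisor function. This is a dual form of the switching to overrings in [BST].

Pairs with a rational common zero also contribute at order $X^{5/6}$, as in [ST2], and are treated separately.

## Background and notation

Let $S$ be the space of ternary forms $A=\sum_{i\le j}a_{ij}z_iz_j$, and let $V=S^2$. Write $\det A$ for four times the determinant of the Gram matrix. The dual $S^*$ consists of symmetric matrices, paired so that $\langle A,ww^t\rangle=A(w)$. For a sublattice $W\subset\mathbb Z^3$, $A_W$ is the restriction of $A$, and $S^*(W)$ is the lattice of symmetric tensors in $W\otimes W$.

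The group $G=(\mathrm{GL}_2\times\mathrm{GL}_3)/\mathbb G_m$ acts on $V$, with discriminant $D$ of degree 12. A bar denotes reduction modulo $p$, and $c(\cdot)$ is the gcd of the entries. Finite Fourier transforms are normalized as averages. Put
$$T=X^{1/6},\qquad H=T^{1/2}.$$
The notation $a\lesssim b$ means $a\ll_\varepsilon T^\varepsilon b$. A quantity is *negligible* if it is $O(T^{-C})$ for every $C$. Moduli are squarefree, and local functions are extended to them multiplicatively.

The following results are used.

**(A)** [B1], [WY]. The $G(\mathbb Q)$ orbits with $D\ne0$ correspond to étale quartic algebras $K$, and have stabilizer $\operatorname{Aut}K$. An integral $x$ determines an order, and $D(x)=\operatorname{ind}(x)^2D_K$. The maximal order corresponds to one $G(\mathbb Z)$ orbit, with the same stabilizer. The same holds over $\mathbb Z_p$, where maximality depends only on $x\bmod p^2$. By [BH], the shape is given by a smooth $\mathrm{GL}_2(\mathbb R)$-invariant, $\mathrm{GL}_3(\mathbb R)$-equivariant map $\operatorname{sh}$ from $\{D\neq0\}$ to positive definite forms up to scale.

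**(B)** There are $O(X^{1+\varepsilon})$ étale quartic algebras with $|D_K|\le X$ [B2]. Of these, $O(X^{0.78})$ are $A_4$ fields [B+].

**(C)** There are $O(R^{3+\varepsilon})$ singular integral ternary forms of size at most $R$ [EK].

**(D)** [H3, Theorem 2]. Let $p>3$, and let $\chi_p$ be the indicator function of non-maximal pairs modulo $p^2$. Then $\hat\chi_p(\eta,\xi)=0$ unless $\bar\eta,\bar\xi$ are linearly dependent. For $\eta\not\equiv0\bmod p^2$, the tables there give these bounds.

| Condition on $\eta$ | $\hat\chi_p(\eta,0)$ |
|---|---|
| $p\Vert\eta$, and $\eta/p$ has rank one mod $p$ | $O(p^{-4})$ |
| $p\Vert\eta$, otherwise | $O(p^{-5})$ |
| $\eta\in S^*(\mathbb Zv+p\mathbb Z^3)$ for some $v$, and $\bar\eta\neq0$ | $O(p^{-5})$ |
| $\bar\eta$ of rank one, otherwise | $O(p^{-8})$ |
| $\bar\eta$ of rank at least two | $0$ |

## 2. Conditions of maximality

Let $p>3$. For a point $v$ or a line $\ell$ in $\mathbb P^2(\mathbb F_p)$, let $W_v,W_\ell\subset\mathbb Z^3$ be the corresponding sublattices, of index $p^2$ and $p$. Let $M_v$ and $M_\ell$ be the lattices of forms whose restrictions to them are divisible by $p^2$. These have index $p^4$ and $p^8$. Their annihilators modulo $p^2$ are $S^*(W_v)$ and $S^*(W_\ell)$.

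For $u\in\mathbb P^1(\mathbb F_p)$ define the index $p^5$ lattice
$$\Lambda_{u,v}=\{(A,B):A(v)\equiv B(v)\equiv0\bmod p,\ u_1A+u_2B\in M_v\}.$$
Set
$$\Psi_v=\sum_u\mathbf 1_{\Lambda_{u,v}},\qquad \Psi_p=\sum_v\Psi_v,\qquad E_p=\Psi_p-\chi_p.$$
For $p=2,3$ set $\Psi_p=0$ and $E_p=-\chi_p$. Then
$$\mathbf 1_{\max}=\sum_n\mu(n)\chi_n,\qquad \mu(n)\chi_n=\sum_{qm=n}\mu(q)\Psi_qE_m.\tag{2.1}$$

Call $\bar x$ *degenerate* if its forms are dependent, share a linear factor, or share a singular point. Call it *bitangent* if it lies in $\mathscr O_{1^21^2}$ or $\mathscr O_{2^2}$, that is, if its pencil is spanned by a double line and a conic transverse to that line. Bhargava's criterion, in the form [H3, Lemma 3], gives the following.

- Degenerate pairs are non-maximal.
- A pair above $\mathscr O_{2^2}$ is non-maximal exactly when a primitive combination of its forms lies in some $M_\ell$.
- Any other pair is non-maximal exactly when $\Psi_p>0$.

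Hence $E_p$ vanishes unless $\bar x$ is degenerate or bitangent.

**Lemma 1.** *The integrals of $\Psi_p$ and $|E_p|$ over $V(\mathbb Z_p)$ are $O(p^{-2})$ and $O(p^{-4})$. Over the pairs whose algebra is ramified they are $O(p^{-3})$ and $O(p^{-5})$.*

*Proof.* The table defines lattices by lower bounds for the valuations of the coefficients, in the order $11,12,22,13,23,33$.

| | $A$ | $B$ | Index | $G(\mathbb Z_p)$-translates |
|---|---|---|---|---|
| $L_0$ | 210100 | 100000 | $p^5$ | $O(p^3)$ |
| $L_1$ | 212110 | 101000 | $p^9$ | $O(p^5)$ |
| $L_2$ | 210100 | 210100 | $p^8$ | $O(p^4)$ |
| $L_3$ | 211100 | 112010 | $p^{10}$ | $O(p^6)$ |
| $L_4$ | 111000 | 111000 | $p^6$ | $O(p^2)$ |
| $L_5$ | 222110 | 000000 | $p^8$ | $O(p^4)$ |
| $L_6$ | 111111 | 000000 | $p^6$ | $O(p)$ |

The translates of $L_0$ are the $\Lambda_{u,v}$. The translates of $L_1,L_2,L_3$, counted with multiplicity, are their pairwise intersections. By the criterion, $|E_p|$ is at most $\binom{\Psi_p}2$ plus the number of translates of $L_4,L_5,L_6$ containing $x$. This gives the first claim.

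For the second it suffices to show that a random element of $L_j$, $j\le5$, is ramified with probability $O(1/p)$. Make the following substitutions.

- On $L_0$: $z_1\mapsto z_1/p$ and $B\mapsto pB$. The reduction is a general pair with $z_1\mid\bar B$.
- On $L_2$: $z_1\mapsto z_1/p$. The reduction is a general pair.
- On $L_3,L_4$: $z_3\mapsto pz_3$ and $x\mapsto x/p$. The reduction is a general pair with $z_2\mid\bar A$ and $z_1\mid\bar B$, respectively a general pair vanishing at $(0,0,1)$.
- On $L_5$: $z_3\mapsto pz_3$ and $A\mapsto A/p^2$. The reduction is a general pair with $\bar B$ independent of $z_3$.
- On $L_1$: one may assume $p\nmid b_{12}$. Clear $a_{12}$ using $B$ and proceed as for $L_5$. Now $\bar B=b_{12}z_1z_2$, and $\bar A$ is general subject to $a_{12}=0$.

In each case $D$ does not vanish identically on the reduction. ∎

**Lemma 2.** *For $U\le X$,*
$$\sum_{\substack{x\in G(\mathbb Z)\backslash V(\mathbb Z)\\0<|D(x)|\ll X}}\ \sum_{qm^3>U}\Psi_q(x)|E_m(x)|\lesssim X/U.$$

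*Proof.* Fix $\sigma<1$ and put $\omega_p=1+p^\sigma\Psi_p+p^{3\sigma}|E_p|$. Let $x_K$ be the maximal pair of $K$. Let $Z_p(K)$ be the sum of $\omega_p(gx_K)\operatorname{ind}(gx_K)^{-2}$ over those $g\in G(\mathbb Z_p)\backslash G(\mathbb Q_p)$ with $gx_K$ integral. The sum in the lemma is
$$\ll XU^{-\sigma}\sum_{|D_K|\ll X}|D_K|^{-1}\prod_pZ_p(K).$$
The measure $dx/|D(x)|_p$ is invariant, and $G(\mathbb Z_p)x_K$ has volume $\asymp|D_K|_p$. Since $\chi_p\le\Psi_p+|E_p|$,
$$Z_p(K)-1\ll|D_K|_p^{-1}\int_{V(\mathbb Z_p)\cap G(\mathbb Q_p)x_K}\big(p^\sigma\Psi_p+p^{3\sigma}|E_p|\big).$$
By Lemma 1 this is $O(p^{\sigma-2})$ if $p\nmid D_K$. It is $O(p)$ if $p>3$ is totally ramified, and $O(1)$ otherwise. Hence $\prod Z_p\lesssim g_K$, the product of the totally ramified primes $p>3$.

Algebras with cubic resolvent algebra $C$ are parametrized, with bounded multiplicity, by $H^1(\mathbb Q,M_C)$, where $M_C$ is a twisted Klein four-group. Let $f_K$ be the product of the primes $p>3$ at which the class is non-trivial on inertia. Then $|D_K|\asymp|D_C|f_K^2$ and $g_K\mid f_K$. The classes with $f_K\mid f$ form a group, in which those with $f_K=1$ have index $O(f^\varepsilon)$. Therefore, by (B),
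$$\sum_{|D_K|\ll X}\frac{g_K}{|D_K|}\lesssim\sum_{f\ll X}\frac1f\sum_{|D_K|\ll X,\ f_K=1}\frac1{|D_K|}\lesssim1.$$
Now let $\sigma\to1$. ∎

## 3. The counting integral

Write $\Phi=\sum_{\gamma\in\mathrm{SL}_3(\mathbb Z)}\phi\circ\gamma$, with $\phi$ smooth and compactly supported. On the real orbit of signature $i$, the function $\phi(\operatorname{sh}x)\omega(|D(x)|)$ has compact support modulo $\mathrm{SL}_2(\mathbb R)$. Put
$$f(x)=f^\circ(x)\,\phi(\operatorname{sh}x)\,\omega(|D(x)|).$$
Here $f^\circ\ge0$ is smooth, $\mathrm{SO}_2$-invariant and compactly supported in that real orbit, and has the same integral over each $\mathrm{SL}_2(\mathbb R)$ orbit concerned. Since $D\neq0$ on the support of $f$, both forms have rank at least two there.

For $h\in\mathrm{SL}_2(\mathbb R)$ set $f_h(x)=f(h^{-1}x/H)$. Use the coordinates
$$h=\begin{pmatrix}1&0\\s&1\end{pmatrix}\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix},\qquad dh=\frac{ds\,dt}{t^3},\qquad R=\frac Ht.$$
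Thus $f_h(A,B)=f(A/R,(B-sA)R/T)$. Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$, and let $\Gamma_\infty$ be its lower triangular subgroup.

The following exact partition of unity is of the kind used by Nelson [N]. The function $\varphi(z)=(2\pi|z|^2-1)e^{-\pi|z|^2}$ on $\mathbb R^2$ satisfies $\hat\varphi=-\varphi$. Its sum over a unimodular lattice therefore vanishes, and its sum over the non-zero vectors is 1. Put $\kappa(t)=\sum_{j\ne0}\varphi(j/t,0)$. Then
$$\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\kappa(t(\gamma h))=1.$$
As $t\to0$, $\kappa$ decays rapidly. As $t\to\infty$, so does $\kappa-1$, because $\int\varphi(y,0)\,dy=0$. In particular the sum of absolute values is bounded.

Define
$$I(\Theta)=\int_0^\infty\kappa(t)\int_0^1\sum_{\substack{(A,B)\in V(\mathbb Z)\\ \det A\ne0}}\Theta(A,B)f_h(A,B)\,dh,\qquad \mathfrak c=\hat f(0)\int_0^\infty\kappa(t)\frac{dt}{t^3}.$$
Only the range $1\ll R\lesssim H$ contributes, up to a negligible error.

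**Lemma 3.** *With $f^\circ$ suitably normalized, the sum in Theorem 1 equals $I(\mathbf 1_{\max})+O(X^{0.78})$.*

*Proof.* For an $S_4$ field, $\det A\ne0$ automatically, and unfolding gives the required weight. Any other algebra has weight $O(1)$, and occurs only if the successive minima of $\mathcal O_K/\mathbb Z$ are all $\asymp X^{1/6}$.

This excludes non-trivial idempotents. It also forces any quadratic subfield to have discriminant $|d|\gg X^{1/3}$. Such fields number $\lesssim\sum_{|d|\gg X^{1/3}}X/d^2\ll X^{2/3}$. The remaining $A_4$ fields are covered by (B). ∎

Let $\Theta$ be $\Gamma$-invariant and periodic modulo $n^2$. Write $\hat\Theta(A;\xi)$ and $\tilde f(A;\xi)$ for the Fourier transforms in $B$ alone. Invariance under $B\mapsto B+A$ shows that $\hat\Theta(A;\xi)=0$ unless $n^2\mid\langle A,\xi\rangle$. Poisson summation in $B$, followed by integration in $s$, gives
$$I(\Theta)=T^5\int_0^\infty\kappa(H/R)\sum_{\det A\neq0}\ \sum_{\langle A,\xi\rangle=0}\hat\Theta(A;\xi)\,\tilde f\Big(\frac AR;\frac{T\xi}{Rn^2}\Big)\frac{dR}{R^5}.\tag{3.1}$$
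Put $F(A)=\tilde f(A;0)$.

Let $T\in[T_0,4T_0]$. Fix a sufficiently small $\alpha>0$ and set
$$N=T_0^{3/10},\qquad Y=T_0^\alpha,\qquad U=T_0Y^{1/100}.$$
By Lemma 2, the terms of (2.1) with $qm^3>U$ contribute $\lesssim T^5Y^{-1/100}$. The remaining terms have *small modulus*, $qm\le N$, or *large modulus*, $qm>N$.

## 4. Evaluation of exponential sums

A *local term* at $p$ is a weight multiplied by the indicator function of the conditions
$$a\mid A_W,\qquad \xi\in bS^*(W),$$
with data from the following table. In types 1–3 it is summed over $v$ or $\ell$. In type 1 it is also required that $p^2\nmid A_W$.

| Type | $W$ | $a$ | $b$ | Weight |
|---|---|---|---|---|
| 1 | $W_v$ | $p$ | 1 | $p^{-3}$ |
| 2 | $W_v$ | $p^2$ | 1 | $p^{-3}+p^{-1}\mathbf 1_{p\mid\xi}$ |
| 3 | $W_\ell$ | $p$ | 1 | $p^{-4}$ |
| 4 | $\mathbb Z^3$ | 1 | $p$ | $p^{-3}(p,\det A)$ |
| 5 | $\mathbb Z^3$ | 1 | 1 | $p^{-6}$ |
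| 6 | $\mathbb Z^3$ | $p$ | $p^2$ | 1 |

**Lemma 4.** *The transform $\hat\Psi_v(A;\xi)$ is bounded by the terms of types 1 and 2 at $v$. The transform $\hat E_p(A;\xi)$ is bounded by a constant times the sum of all six types. For $E_p$, the weight in type 1 may be replaced by $p^{-4}$ when $v$ is a smooth point of $\bar A$.*

*Proof.* Type 5 covers $p=2,3$, so let $p>3$.

Suppose $A(v)\equiv0$. Each of the $p$ points $u\neq(1,0)$ confines $B$ to a coset of $M_v$. The point $u=(1,0)$ occurs only if $A\in M_v$, and then imposes only $B(v)\equiv0\bmod p$. This proves the first claim.

*Case $\bar A=0$.* Here $\chi_p=1$, which gives type 6.

*Case $\bar A$ of rank one.* Let $\ell$ be its line, all of whose points are singular. It suffices to bound $\hat\chi_p$. If $A\in M_\ell$ then $\chi_p=1$, and $\hat\chi_p$ is bounded by type 2 summed over $v\in\ell$.

Otherwise $A_1=A|_\ell/p$ is a non-zero binary form modulo $p$, and $\chi_p$ depends only on $\bar B$. It equals the part $u=(1,0)$ of $\Psi_p$, unless $\bar B|_\ell$ is a multiple of $A_1$ or $\bar B$ is singular at a point of $\ell$. These exceptions have density $O(p^{-2})$, which gives type 4.

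*Case $\bar A$ of rank at least two, bitangent pairs.* Let $\ell$ be the double line of the pencil. Then $E_p=\pm1$ if $B\in\mathbb ZA+M_\ell$, and $E_p=0$ otherwise. The sign depends only on $A$ and $\ell$. So this part of $E_p$ is a signed sum, over $\ell$ transverse to $\bar A$, of
$$\mathbf 1_{\mathbb ZA+M_\ell}-\mathbf 1_{\mathbb ZA+(M_\ell\cap pS)}.$$
The two lattices have index $p^6$ and $p^7$. Their transforms are supported on $\xi\in S^*(W_\ell)$ and on $\bar\xi\ell=0$, respectively.

Suppose $\bar\xi\ne0$. At most $p+1$ lines satisfy the second condition. At most two satisfy the first, unless $\xi\in S^*(W_v)$ for some $v$. In that case $p+1$ lines do, and $A(v)\equiv0$ because $\langle A,\xi\rangle\equiv0$. The contribution is thus $O(p^{-6})$, together with $O(p^{-5})$ on the support of type 1 or 2.

*Case $\bar A$ of rank at least two, degenerate pairs.* Here $E_p=\Psi_p-1$. The constant and the terms $u=(1,0)$ depend only on $\bar B$, so they do not contribute when $\bar\xi\neq0$. Each other $(u,v)$ confines $B$ to a coset of one of the following lattices.

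- $M_v$, if $v$ is singular on $\bar A$.
- $\{B\in M_v:\ell\mid\bar B\}$, if $v$ is a smooth point on a component $\ell$ of $\bar A$. This has index $p^5$ and contains $M_\ell$.
- $M_v\cap pS$, of index $p^7$, if $\bar A$ is smooth.

All three contain $M_v\cap pS$. Hence $\bar\xi$ is a multiple of $vv^t$, and only one $v$ occurs. Summing over $u$ gives types 1 or 2, type 3, and type 5, respectively.

Finally, degenerate $\bar B$ have density $O(p^{-3})$. The descriptions in the last two cases therefore show that $|E_p(A,\cdot)|$ has mean $O(p^{-3})$. So type 4 covers $p\mid\xi$. ∎

Now consider $\xi=0$, and let $\Theta_p$ be any of $\Psi_p,E_p,\chi_p$. For $p>3$, the forms with $p\nmid\det A$ make up one orbit up to scaling. On it $\hat\Theta_p(A;0)$ equals a constant $r_p\ll p^{-2}$. Put $r_2=r_3=0$ and
$$g_p(A)=\hat\Theta_p(A;0)-r_p.$$
Write $g_k=\prod_{p\mid k}g_p$, for any choice of the $\Theta_p$. The primes 2 and 3 affect only implied constants below.

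**Lemma 5.** *For $p>3$, the function $g_p$ is supported on $p\mid\det A$, and*
$$g_p(A)\ll p^{-2}+p^{-1}\#\{v:A\in M_v\}+\mathbf 1_{p\mid A}.$$
*Also $\hat g_p(0)\ll p^{-3}$, and $\hat g_p(\eta)$ obeys the bounds of (D) for $\eta\not\equiv0\bmod p^2$.*

*Proof.* The first two bounds follow from Lemma 4. For the last, note that $\hat\Psi_p(\eta,0)$ is $p^{-5}$ times the number of $(u,v)$ with $\eta\in S^*(W_v)$ and $u_2\eta\in p\mathbb Zvv^t+p^2S^*$. So $\hat\Psi_p$ obeys the bounds of (D), and hence so does $\hat E_p$. ∎

## 5. Counting on sublattices

Let $W\subset\mathbb Z^3$ have index $\asymp\iota$ and successive minima of dyadic sizes $\lambda_1\le\lambda_2\le\lambda_3$. Order the six products $\lambda_i\lambda_j$ as $\pi_1\le\dots\le\pi_6$, and index the coordinates of $S$ and $S^*$ accordingly. The products $\Delta_j=\pi_1\cdots\pi_j$ are, up to constants,
$$\lambda_1^2,\quad \frac{\iota\lambda_1^2}{\lambda_3},\quad\min\Big(\iota\lambda_1^3,\frac{\iota^3}{\lambda_3^3}\Big),\quad\frac{\iota^3\lambda_1}{\lambda_3^2},\quad\frac{\iota^4}{\lambda_3^2},\quad\iota^4.$$
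By inspection, with $\Delta_0=1$,
$$(\lambda_1/\lambda_3)^2\Delta_j^{-1}\ll\iota^{-2j/3}\qquad(0\le j\le6).\tag{5.1}$$

**Lemma 6.** *A non-negative sum over such $W$, together with forms and tensors on $W$, is $\ll(\lambda_1/\lambda_3)^2$ times the corresponding sum over*

- *their coordinates in a basis $w_1,w_2,w_3$ of $W$, with $|w_i|\ll\lambda_i$ and $w_1$ a shortest vector, and*
- *the position of the overlattice $\mathbb Z^3$ relative to that basis.*

*Proof.* Unipotent changes of a reduced basis give $\gg(\lambda_3/\lambda_1)^2$ such bases of each $W$. Suppose two basis matrices $\gamma,\gamma'$ give the same overlattice. Then $\gamma'\gamma^{-1}$ is integral. It is also bounded, because $\gamma\operatorname{diag}(\lambda_i)^{-1}$ and $\gamma'\operatorname{diag}(\lambda_i)^{-1}$ are bounded with determinant $\asymp1$. So each overlattice arises from $O(1)$ matrices. ∎

At a prime where $W=W_v$, the overlattice is determined by the plane $p\mathbb Z^3/pW\subset W/pW$. There are $O(p^2)$ positions, and likewise when $W=W_\ell$.

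**Lemma 7.** *Let $\mathcal G=\sum b_kg_k$ be a finite sum with $b_k\lesssim\min(1,k/N')$. Let $F$ be supported in a fixed compact set of forms of rank at least two, with $\partial^\beta F\ll\epsilon^{-|\beta|}$. Suppose $1\le\rho=\epsilon R\le R\le T$ and $1\le J\le T^2$. Then, up to a negligible error,*
$$\sum_{\det A\ne0}\mathcal G(A)F(A/R)-\hat{\mathcal G}(0)R^6\!\int\! F\ \lesssim\ \|F\|_\infty\Big(\frac{R^6}{J^2}+R^3\Big)+\|F\|_1R^6\Big(\frac{\rho^{-3/2}}{\max(N',\rho^{1/2})}+\frac{J^2}{\rho^6}\Big).$$

*Proof.* Three estimates are needed, for $k$ in a dyadic range $k\sim P$ and for $|A|\ll R$:
$$\sum_{k\sim P}\sum_{\det A\ne0}|g_k(A)|\lesssim R^6P^{-2},\qquad\sum_{k\sim P}\sum_{\operatorname{rank}A=2}|g_k(A)|\lesssim R^3,\tag{5.2}$$
$$\sum_{k\sim P}\ \sum_{0<|\eta|\lesssim P^2/\rho}|\hat g_k(\eta)|\lesssim P^{-1}\rho^{-3/2}+P^2\rho^{-6}.\tag{5.3}$$
Given these, discard $k>J$ using the first estimate and $\hat g_k(0)\lesssim k^{-3}$. Restore the singular forms using the second. Then apply Poisson summation and the third, whose sum is empty unless $P\gtrsim\rho^{1/2}$.

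*First estimate.* Factor $k=k_1k_2k_3$, with $k_j\sim P_j$, according to the three terms of Lemma 5. Apply Lemma 6 with $W=W_v$ modulo $k_2$ and $A'=A_W/(k_2^2k_3)$. Then $|A'_j|\ll R_1\pi_j$, where $R_1=R/(P_2^2P_3)$.

Since $A'$ is non-singular, $R_1\iota^{2/3}\gg1$. By (5.1), the number of $A'$, multiplied by $(\lambda_1/\lambda_3)^2$, is $\ll R_1^6\iota^4=R^6P_2^{-4}P_3^{-6}$. Since $k_1\mid\det A'$, the weighted number of moduli and overlattices is $\lesssim P_1^{-2}P_2^2P_3$. The product is $\lesssim R^6P^{-2}$.

*Second estimate.* Lemma 5 gives $g_k(A)\lesssim k^{-1}(k,\operatorname{adj}A)\,c(A)$. Now use (C).

*Third estimate.* Factor $k$ according to which bound for $\hat g_p$ applies. Divide $\eta$ by the prescribed powers of the primes. Use Lemma 6 at the primes in the third row of (D).

The new matrix $\eta'\ne0$ satisfies $|\eta'_j|\lesssim Z/\pi_j$ for some $Z\gtrsim\lambda_1^2$. It has rank at most one modulo $r$, the product of the primes in the first and fourth rows. Its diagonal determines its other entries modulo $r$ in $\lesssim1$ ways. So the number of $\eta'$ is
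$$\lesssim Z^{3/2}\lambda_1^{-3}+\sum_{j=2}^6Z^jr^{-(j-3)^+}\Delta_j^{-1}.$$
Multiply by $(\lambda_1/\lambda_3)^2$, apply (5.1), and sum over moduli and overlattices. For $j\in\{3/2,2,\dots,6\}$ the resulting term is $\rho^{-j}$ times a product of powers of the factors of $k$. The exponent is $-2$ at primes with $p^2\mid\eta$. For the four non-zero rows of (D) it is
$$j-3-(j-3)^+,\qquad j-4,\qquad \tfrac{2j}3-2,\qquad 2j-7-(j-3)^+.$$
Each is at most $2j/3-2$, which proves (5.3). ∎

## 6. Small moduli

Put $\theta=\sum_{n\le N}\mu(n)\chi_n$, and define
$$\mathcal Z(R)=\sum_{\det A\ne0}\hat\theta(A;0)F(A/R)-\hat\theta(0)R^6\int F,\qquad\nu'=\int_0^\infty\mathcal Z(R)\frac{dR}{R^5}.$$
For $R\ge T$, Poisson summation and the second bound of (5.2) give $\mathcal Z(R)\ll R^{3+\varepsilon}$. Thus the integral converges.

**Lemma 8.** $I(\theta)=\mathfrak c\,\hat\theta(0)T^6+\nu'T^5+O(T^{4.9+\varepsilon})$.

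*Proof.* First include the singular $A$. The integral then folds up to an integral over $\Gamma\backslash\mathrm{SL}_2(\mathbb R)/\mathrm{SO}_2$. For each $\chi_n$, apply Poisson summation in all twelve variables, and sort the frequencies $(\eta,\xi)$ by the dimension of their span.

The zero frequency gives the first term.

Suppose $\eta,\xi$ are independent. By (D) they contribute only if $|\eta\wedge\xi|\gg n$. The integral over their $\Gamma$ orbit unfolds, and is $\ll T^6(T|\eta\wedge\xi|/n^4)^{-C}$. Since $n^3\ll T^{0.9}$, these frequencies are negligible.

The remaining frequencies are the translates by $\Gamma_\infty\backslash\Gamma$ of the $(\eta,0)$ with $\eta\ne0$. Unfold, and reverse the Poisson summation in $\eta$. The result is $\nu'T^5$, with the singular $A$ included in $\mathcal Z$.

It remains to remove the singular $A$ from both sides. For $R\le T^{1/10}$ their contributions agree up to a negligible error, because only $\xi=0$ matters in (3.1). For $R>T^{1/10}$ both contributions are $\lesssim T^5\int R^{-2}dR\ll T^{4.9}$. Here (C), (5.2) and the bound $\theta(x)\lesssim1$ are used. ∎

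## 7. Large moduli

In this section $n=qm>N$ and $qm^3\le U$. Write $\Psi_q=\sum_v\Psi_v$, with $v\in\mathbb P^2(\mathbb Z/q\mathbb Z)$, and apply (3.1) to each $\Psi_vE_m$.

Call a term *central* if $t\le Y$ and $m\le Y$. A central term is

- *rational* if $W_v$ contains a non-zero vector of length at most $Y$ at which $A$ vanishes;
- *balanced* if $q\ge T_0/Y^4$ and $W_v$ has no non-zero vector shorter than $q^{2/3}/Y^2$.

These two classes are disjoint. All other terms, central or not, are *ordinary*.

### 7.1. The zero frequency

The sum over large moduli of $\mu(q)\hat\Psi_q(A;0)\hat E_m(A;0)$ has the form $\mathcal G$ of Lemma 7, with $N'=N$.

For $R\ge T^{1/10}$, take $\epsilon=1$ and $J=R^{1.1}$. The error is $\lesssim R^{3.8}+R^{4.5}/N$. For smaller $R$, (5.2) shows that both the sum and its main term are $\lesssim R^6/N$.

In either case the error is $\lesssim R^4T^{-1/50}$. Hence the terms with $\xi=0$, of all three classes together, contribute
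$$\mathfrak c\,T^6\sum\mu(q)\hat\Psi_q(0)\hat E_m(0)+O(T^{5-1/50+\varepsilon}).\tag{7.1}$$

### 7.2. Ordinary terms

**Lemma 9.** *The ordinary terms with $\xi\ne0$ contribute $\lesssim T^5Y^{-1/4}$.*

*Proof.* Apply Lemma 4. Factor $n=n_1\cdots n_6$ by type, with each factor in a dyadic range. The primes of $q$ have type 1 or 2.

Let $W$ be the intersection of the local lattices, and let $a,b$ be the products of the local values. Put $L=n_1n_2n_3$, so that $\lambda_3\ll L$ and $\iota\ll L^2$.

In a basis as in Lemma 6, the coordinates $A'=A_W/a$ and $\xi'=\xi/b$ satisfy
$$|A_j'|\ll R_1\pi_j,\qquad|\xi_j'|\lesssim\Xi/\pi_j,\qquad\langle A',\xi'\rangle=0,\qquad\text{where }R_1=\frac Ra,\quad\Xi=\frac{n^2R}{bT}.$$

*Moduli and overlattices.* Fix $A'$ and $\xi'$. At a prime of type 1, the plane of the overlattice is a component of the non-zero conic $\bar A'$. Thus $n_1\mid\det A'\ne0$, and there are at most two planes per prime.

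At a prime of type 2, the condition $p\mid\xi$ says that the linear form defining the plane is isotropic for $\bar\xi'$. This leaves $O(p\cdot(p,c(\xi')))$ planes.

The total weight of the moduli and overlattices is therefore
$$\lesssim\Omega=n_1^{-3}n_2n_3^{-1}n_4^{-2}n_5^{-5}n_6.$$

*Orthogonal pairs.* Let $i$ be the first index with $A_i'\neq0$, and let $k$ be the last index with $\xi_k'\ne0$. Non-singularity gives $i\le3$, and orthogonality gives $i\ne k$. Ignoring the equation, the number of pairs is
$$\lesssim\prod_{j\ge i}R_1\pi_j\prod_{j\le k}\Xi/\pi_j.$$
If $i<k$, the equation saves a factor $R_1\Xi$. Indeed, if some product $A_j'\xi_j'$ is non-zero, then it is determined by the others and the divisor bound applies. Otherwise $\xi_i'=A_k'=0$, which saves $R_1\Xi\pi_k/\pi_i\ge R_1\Xi$.

If $i=3$ then $a'_{13}\ne0$, so the count may be multiplied by $R_1\lambda_1\lambda_3\gg1$. Thus for both $i=2$ and $i=3$ the first product is $\ll R_1^5\iota^4\lambda_3/(\lambda_1^2\lambda_2)$.

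Now multiply by $(\lambda_1/\lambda_3)^2$. For $i=1$ the result is
$$R_1^5\Xi^{k-1}\iota^4(\lambda_1/\lambda_3)^2/\Delta_k,\qquad 2\le k\le6.$$
By (5.1) this is $\ll R_1^5\Xi^{k-1}\iota^{4-2k/3}$. The two extreme cases are bounded by
$$\mathrm I=R_1^5\Xi\iota^{8/3},\qquad \mathrm{II}=R_1^5\Xi^5(\lambda_1/\lambda_3)^2.$$
For $i\ge2$, that is for $A(w_1)=0$, the result is bounded by one of
$$\mathrm{III}=R_1^5\Xi\iota^3/\lambda_1,\qquad\mathrm{IV}_k=R_1^4\Xi^{k-1}G_k/\lambda_1\quad(3\le k\le6).$$
Here $G_k=\iota^3\lambda_1^2/\Delta_k$, so that
$$G_3\ll\iota L^2,\qquad G_4\ll\iota^{1/2}L^{3/2},\qquad G_5\ll L,\qquad G_6\ll\iota^{-1/3}.$$
The case $(i,k)=(3,2)$ is counted without the extra multiplication. It gives $R_1^4\Xi^2\iota^2/\lambda_1^2\ll\mathrm{IV}_3$.

*Exponents.* By (3.1), each bound is to be multiplied by $\Omega/R^4$. Put $\tau=R/H\lesssim1$. Apart from its displayed factor in $\lambda_1$ and $\lambda_3$, each product is $\lesssim\tau^2T^{-\vartheta}\prod n_j^{e_j}$, with the following exponents.

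| | I | II | III | IV$_3$ | IV$_4$ | IV$_5$ | IV$_6$ |
|---|---|---|---|---|---|---|---|
| $\vartheta$ | 0 | 2 | 0 | 1 | 3/2 | 2 | 5/2 |
| $e_1$ | −2/3 | 2 | 0 | 1 | 3/2 | 2 | 7/3 |
| $e_2$ | −5/3 | 1 | −1 | 1 | 3/2 | 2 | 7/3 |
| $e_3$ | −4/3 | 4 | −1 | 2 | 3 | 4 | 14/3 |
| $e_4$ | −1 | 3 | −1 | 0 | 1 | 2 | 3 |
| $e_5$ | −3 | 5 | −3 | −1 | 1 | 3 | 5 |
| $e_6$ | −4 | −4 | −4 | −3 | −3 | −3 | −3 |

Column I gives $\lesssim N^{-2/3}$. The intermediate cases $i=1$, $3\le k\le5$, give $\lesssim N^{-1/6}Y$ by interpolation between I and II.

In the other columns $e_1,e_2\le\vartheta$. Also $e_j\le3\vartheta-1$ for every $j$, except for $e_1$ in column III.

Column II therefore gives
$$\lesssim\tau^2(\lambda_1/\lambda_3)^2(qm^3/T)^2m^{-1}.$$
Since $mW_v\subset W\subset W_v$, this is $\lesssim Y^{-1/4}$ unless the term is balanced.

For the exceptional entry, let $p\mid m$ have type 1. If its point is smooth on $\bar A$, Lemma 4 supplies an extra factor $p^{-1}$. If the point is singular, then $p\mid w_1$. Otherwise $A(w_1)=0$ would force $p^2\mid A_W$. Hence the product of these singular primes is $\ll\lambda_1$.

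Columns III and IV therefore give
$$\lesssim\tau^2(\lambda_1m)^{-1/2}(U/T_0)^{5/2}.$$
Since $A(w_1)=0$ and $w_1\in W_v$, this is $\lesssim Y^{-1/4}$ unless the term is rational. ∎

In the rest of this section, $\lesssim$ also absorbs factors $Y^{O(1)}$.

### 7.3. Balanced terms

**Lemma 10.** *The balanced terms with $\xi\ne0$ contribute $\lesssim T^{5-1/20}$.*

*Proof.* Up to factors $Y^{O(1)}$, one has $q=T$ and $R=H$, and all the minima of $W=W_v$ equal $T^{2/3}$. In a basis of $W$ the relevant frequencies have entries $\lesssim Z=T^{1/6}$.

First restore the singular $A$. In the notation of Lemma 9, $A'$ has size $\lesssim T^{5/6}/n_2$. Without the divisor bound, the total weight of the moduli and overlattices is $\lesssim n_1^{-2}n_2$. By (C), the inner sum of (3.1) changes by
$$\lesssim n_1^{-2}n_2(T^{5/6}/n_2)^3Z^6\lesssim T^{3/2}\lesssim R^4T^{-1/2}.$$

Now fix $h$, before integrating in $s$, and apply Poisson summation in $A$ as well. Each quadruple $(q,u,v,(\eta,\xi))$ with $\xi\ne0$ contributes $\lesssim T^6q^{-5}\lesssim T$. It occurs only if
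$$\eta,\xi\in S^*(W),\qquad u_1\xi-u_2\eta\in q\mathbb Zvv^t+q^2S^*.$$
Let $\ell$ be the linear form modulo $q$ which defines the plane of the overlattice. In the basis of $W$, the last condition implies
$$(u_1\xi'-u_2\eta')\ell\equiv0\bmod q.\tag{7.2}$$
It suffices to account for all but $\lesssim T^{4-1/20}$ of the quadruples. They are counted by Lemma 6.

*Independent $\eta',\xi'$.* Let $d$ be the discriminant of the cubic form $\det(u_1\xi'-u_2\eta')$. Put $c=c(\eta',\xi')$ and $c_2=c(\eta'\wedge\xi')$.

The number of solutions $(u,\ell)$ of (7.2) modulo $p$ is $\ll(p,d)(p,c_2)(p,c)$. This is because a simple root of the cubic has corank one, and a pencil has at most two members of rank one.

For $d\neq0$, the sum over $q$ is $\lesssim Tc_2\lesssim TZ^2$. This gives $TZ^{14}=T^{10/3}$ in all. For $d=0$ the sum is $\lesssim T^2c$. This gives $T^2Z^{11}=T^{23/6}$ in all.

*Dependent $\eta',\xi'$.* Write $(\eta',\xi')=y\otimes\zeta$, with $y\in\mathbb Z^2$ primitive. Let $q'$ be the product of the primes of $q$ at which $u\ne y$ in $\mathbb P^1$.

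Given $y$, $\zeta$ and $q'$, the number of $(q,u,\ell)$ is $\lesssim T^3c(\zeta)/q'$. Moreover $q'\mid\det\zeta$ and $|\zeta|\lesssim Z/|y|$. Hence the quadruples with $\max(|y|,q')>T^{1/20}$ number
$$\lesssim T^3(Z^6T^{-1/20}+Z^5)\lesssim T^{4-1/20}.$$

There remain $\lesssim T^{3+3/20}$ choices of $(q,u,v,y)$. For each of them, $\zeta$ runs over the non-zero integral matrices with a weight periodic modulo $q'm^2$. The Fourier transform of $f_h$ varies in $\zeta$ on a scale $\gtrsim Z/|y|$, which exceeds this period by a power of $T$.

The sum with $\zeta=0$ included is therefore, up to a negligible error, a multiple of $\int\hat f(y'\otimes\zeta)\,d\zeta$ for some $y'\ne0$. This is an integral of $f$ over dependent pairs, and so it vanishes. Each choice thus contributes only the size of the omitted term $\zeta=0$. ∎

### 7.4. Rational terms

For primitive $w\in\mathbb Z^3$, let $S_w=\{A:A(w)=0\}$.

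**Lemma 11.** *The rational terms with $\xi\neq0$ contribute $\nu''T^5$, with an error $\lesssim T^{4.9}$. Here*
$$\nu''=\sum_{|w|\le Y}b(w)\int_{S_w(\mathbb R)^2}f,$$
*and the numbers $b(w)\ll T_0^{O(1)}$ do not depend on $T$ or $f$.*

*Proof.* Here $q>N/Y$, so all vectors of $W_v$ of length at most $Y$ are proportional. Let $kw$ be the shortest, with $w$ primitive. Then $q=kq'$, where $q'$ is the product of the primes at which $v=w$.

Take coordinates with $w=(1,0,0)$, at a cost $Y^{O(1)}$. The conditions at $km$ give a weight $\lesssim1$, periodic modulo $(km)^2$.

*Restoring $\xi=0$.* By Lemma 4, $\hat\Psi_v(A;0)\lesssim q^{-3}(q,a_{12},a_{13})^2$. Also $(a_{12},a_{13})\ne0$, since $A$ is non-singular. So the terms with $\xi=0$ total $\lesssim T^5H\sum_qq^{-3}\lesssim T^{4.9}$. After restoring them, undo the Poisson summation.

*Pairs with $b_{11}\ne0$.* Write $q'=q_0q_1$, with $u=(1,0)$ exactly at the primes of $q_0$. Then $q_0$ divides $a_{12}$ and $a_{13}$, and $q_0q_1^2\mid b_{11}$. In particular $q_0q_1^2\lesssim H$. For each of the $q_1$ values of $u$, the coefficients $b_{12},b_{13}$ are determined modulo $q_1$.

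The count is therefore $\lesssim H^{11}q^{-3}$, which sums to $\lesssim T^{4.9}$.

*Pairs with $b_{11}=0$.* Put
$$C=\begin{pmatrix}a_{12}&a_{13}\\b_{12}&b_{13}\end{pmatrix}.$$
This is non-singular, since $D\ne0$. The weight at $p\mid q'$ is $\sigma_p=0$, $1$ or $p+1$, according as $\bar C$ has rank 2, 1 or 0.

By Lemma 2, the restriction $qm^3\le U$ may be dropped, with an error which is included in the tail estimate of Section 3. The complete sum over $q'$ is
$$\sum_{(q',6km)=1}\mu(q')\sigma_{q'}=\prod_{p\nmid6km}(1-\sigma_p).$$
This is at most $c=c(C)$ in absolute value. It vanishes unless every prime factor of $\det C$ divides $6kmc$. For given $c$ there are $\lesssim1$ such determinants, and $\lesssim(H/c)^2$ matrices for each. So the complete sum contributes $\lesssim H^8$.

What remains is the negative of the sum over $q'\le N/(km)$. In it the singular $A$ may be restored, at a cost $\lesssim H^3\cdot H^5\cdot H$ by (C).

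Each weight now has period $\lesssim N$, which is less than $H$ by a power of $T$. The sum over $S_w(\mathbb Z)^2$ is therefore a density times $H^{10}\int_{S_w(\mathbb R)^2}f$, up to a negligible error. This does not depend on $h$. Integrating over $t\le Y$ gives $\nu''T^5$. ∎

## 8. Summation

*Proof of Theorem 1.* Take $\alpha$ small enough that the factors $Y^{O(1)}$ in Lemmas 10 and 11 are at most $T^{1/100}$. By Lemma 1,
$$\sum_{qm^3\le U}\mu(q)\hat\Psi_q(0)\hat E_m(0)=\prod_p(1-\hat\chi_p(0))+O(U^{-1+\varepsilon}).$$
Combine this with (7.1) and Lemmas 2 and 8–11. For some $\delta'>0$ and all $T\in[T_0,4T_0]$,
$$I(\mathbf 1_{\max})=\mathfrak c\prod_p(1-\hat\chi_p(0))\,T^6+\nu_{T_0}T^5+O(T^{5-\delta'}),\qquad\nu_{T_0}=\nu'+\nu''.$$
The number $\nu_{T_0}$ does not depend on $T$. For $f$ supported in a fixed compact set, the implied constant is bounded by a fixed norm $\|f\|_{C^r}$.

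Comparing overlapping ranges gives $\nu_{2T_0}-\nu_{T_0}\ll T_0^{-\delta'}$. Hence there is a limit $\nu(f)$, and
$$\nu(f)=\nu_{T_0}+O(\|f\|_{C^r}T_0^{-\delta'}).\tag{8.1}$$

Lemma 3 now gives an expansion in $X$ and $X^{5/6}$ with a power saving. Its leading coefficient is identified by [BH].

Its second coefficient is a distribution in $\Phi$ and in $\omega$. Rescaling $\omega$ is the same as rescaling $X$, so this distribution is homogeneous in $\omega$. It is therefore a multiple of $\tilde\omega(5/6)$. ∎

## 9. The secondary distribution

A totally real pair $x$ has four real base points. Represent them by vectors $p_j$ with $\sum p_j=0$, and let $\Sigma(x)$ be $\sum p_jp_j^t$, scaled to have trace 1. The stabilizer $S_4$ acts absolutely irreducibly on $\mathbb R^3$, so $\Sigma(x)$ is proportional to the inverse of the Gram matrix of the shape. Every form in the pencil is orthogonal to $\Sigma(x)$.

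The form $A_0$ is primitive, non-singular and indefinite. Choose a positive definite $\Sigma_0\perp A_0$ such that $\Sigma_0A_0$ has distinct eigenvalues. Let $\phi_0\ge0$ be a bump function at $\Sigma_0$, on whose support the eigenvalues stay distinct. Let $f_0$ correspond to $\phi_0$ and to a non-zero $\omega\ge0$.

Choose a real function $\psi$ with $\psi(0)=1$ and $\hat\psi\in C_c^\infty(\mathbb R\setminus\{0\})$. Put
$$\varrho=\langle A_0,\Sigma\rangle,\qquad\phi_\epsilon=\phi_0\,\psi(\varrho/\epsilon),\qquad f_\epsilon=f_0\,\psi(\varrho/\epsilon).$$
Let $\Phi_\epsilon$, $F_\epsilon$ and $F_0$ be the associated functions. The $\Phi_\epsilon$ are uniformly bounded and tend to zero off $\mathscr H(A_0)$. On the line $\mathbb RA_0$ one has $F_\epsilon=F_0\geq 0$, and $F_0$ is not identically zero there.

**Lemma 12.** *There is a decomposition $F_\epsilon=F^{(1)}+F^{(2)}$ such that, for every $C$,*
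$$F^{(1)}(A)\ll\Big(1+\frac{\operatorname{dist}(A,\mathbb RA_0)}\epsilon\Big)^{-C},$$
*and $F^{(2)}$ is a sum of $O(1)$ terms which are $O(\epsilon^C)$ or*
$$\ll\epsilon^2(1+|\varrho_*(A)|/\epsilon)^{-C}.$$
*Here the $\varrho_*$ are smooth functions without critical points. Derivatives of order $j$ of both parts are $O(\epsilon^{-j})$.*

*Proof.* At a given pair, choose real coordinates in which the base points are $(\pm1,\pm1,\pm1)$. Then $\Sigma$ is scalar and $A=\operatorname{diag}(a_1,a_2,a_3)$ has trace zero.

The pencils containing $A$ form a four-dimensional manifold. Its tangent space consists of the $y\in\mathfrak{sl}_3$ with
$$a_iy_{ij}+a_jy_{ji}=0\quad(i\neq j),\qquad\sum a_iy_{ii}=0,$$
and $d\Sigma=y+y^t$.

If the $a_i$ are distinct, $\Sigma$ maps this manifold locally diffeomorphically onto the hyperplane $A^\perp$. This is the case for all $A$ near $\mathbb RA_0$, and $F^{(1)}$ is defined by a smooth cutoff to such $A$. On the hyperplane, $\varrho$ is an affine function of norm $\asymp\operatorname{dist}(A,\mathbb RA_0)$. All moments of $\psi$ vanish, so the first bound follows.

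Away from $\mathbb RA_0$, a critical point with $\varrho=0$ requires a repeated eigenvalue. Up to scaling and permuting the coordinates, this means
$$A=\operatorname{diag}(1,1,-2),\qquad A_0=\beta_1A+\beta_2z_1z_2,\quad\beta_2\ne0.$$
Near such a point the pencils through $A$ are parametrized by $g\in\mathrm{SO}(A)$ and $s\in\mathbb R$. The matrix $\Sigma$ is proportional to $g\operatorname{diag}(1+s,1-s,1)g^t$.

The identity matrix equals $A^{-1}+\frac32e_3e_3^t$. Hence $\varrho$ is a non-vanishing multiple of
$$\tfrac32g_{13}g_{23}+2sg_{21}+(\text{terms of order three}).$$
This is non-degenerate in the local coordinates $g_{13},g_{23},g_{21},s$.

Write $\psi$ as the integral of its Fourier transform and apply stationary phase in four variables. This gives the second bound, with $\varrho_*(A)$ the critical value. Its differential is non-zero because $\varrho$ has no critical points on $V$. Elsewhere, integration by parts gives $O(\epsilon^C)$. ∎

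*Proof of Theorem 2.* Take $T=T_0=\epsilon^{-C_0}$, with $C_0$ so large that the error in (8.1) tends to zero.

The stabilizer of the line through $w$ acts transitively on shapes. So $\varrho$ has no critical points on $S_w(\mathbb R)^2$, uniformly in $w$. Thus $\nu''$ is negligible. Likewise $\int F_\epsilon$ is negligible.

It remains to evaluate $\nu'$. For non-singular $A$,
$$|\hat\theta(A;0)|\le\prod_p(1+\hat\chi_p(A;0))\ll|A|^\varepsilon.$$

*The range $R\le\epsilon^{-7/5}$.* Counting lattice points, $F^{(2)}$ contributes to $\mathcal Z(R)$ an amount
$$\lesssim\epsilon^2R^5(1+\epsilon R)\ll\epsilon^{1/5}R^4.$$
The contribution of $F^{(1)}$ is $\lesssim R(1+\epsilon R)^5\ll R^{5/2}$. This is admissible for $R\ge\epsilon^{-1/2}$. For $R\le\epsilon^{-1/2}$ only the multiples of $A_0$ matter, since any other $A/R$ lies at distance $\gg1/R$ from $\mathbb RA_0$.

*The range $\epsilon^{-7/5}\le R\le T$.* Apply Lemma 7 with $N'=1$. For $F^{(1)}$, one has $\|F^{(1)}\|_\infty\ll1$ and $\|F^{(1)}\|_1\ll\epsilon^5$; take $J=R^{1.1}$. For $F^{(2)}$ the two norms are $O(\epsilon^2)$ and $O(\epsilon^3)$; take $J=\epsilon^{1/2}R$. Together these give
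$$\mathcal Z(R)\lesssim R^{3.8}+\epsilon^{-1}R^{2.2}+\epsilon R^4+\epsilon^{-2}R^2\ll\epsilon^{1/4}R^4.$$

*The range $R\ge T$.* Here $\mathcal Z(R)\ll R^{3+\varepsilon}$, as in Section 6.

Only the multiples of $A_0$ survive in the limit. As $\epsilon\to0$, the coefficient $\hat\theta(A;0)$ tends to $\prod_p(1-\hat\chi_p(A;0))$, which vanishes for imprimitive $A$. Dominated convergence gives
$$\lim_{\epsilon\to0}\nu(f_\epsilon)=2\prod_p\big(1-\hat\chi_p(A_0;0)\big)\int_0^\infty F_0(A_0/R)\frac{dR}{R^5}.$$
Each Euler factor is positive, because $A_0$ belongs to a maximal pair. The factors are $1+O(p^{-2})$ for $p\nmid\det A_0$. Hence the limit is positive. ∎
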